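# Spectral stability of all solitary waves of the massive Gross–Neveu model, and instability below the cubic power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solitary wave of the one-dimensional cubic Soler (massive Gross–Neveu) model with frequency $0<\omega<m$ is spectrally stable. We also prove that the cubic power is the lower endpoint of the stability interval for small-amplitude waves: below it they have an oscillatory instability, except possibly for a discrete set of powers $\kappa<1/2$. The proofs use no spectral hypotheses and no computer assistance.

## 1. Introduction

Scale the mass to $m=1$ and consider
$$
i\partial_t\psi=(J\partial_x+\beta)\psi-|\psi^*\beta\psi|^\kappa\beta\psi,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
$$
with $x\in\mathbb R$, $\psi\in\mathbb C^2$ and $\kappa>0$. For $0<\omega<1$ put $\epsilon=\sqrt{1-\omega^2}$ and $\nu=\sqrt{(1-\omega)/(1+\omega)}$. The solitary wave $e^{-i\omega t}\phi(x)$ is given by
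$$
\phi=\sqrt S\begin{pmatrix}\cosh(\theta/2)\\ \sinh(\theta/2)\end{pmatrix},\qquad
S^\kappa=\frac{(\kappa+1)\epsilon^2}{1+\omega\cosh 2\kappa\epsilon x},\qquad
\tanh\frac\theta2=\nu\tanh\kappa\epsilon x .
$$
Since $\phi^T\beta\phi=S>0$, the absolute value in the nonlinearity does not affect the linearization. The case $\kappa=1$ is the massive Gross–Neveu model.

Let $H=J\partial_x+(1-S^\kappa)\beta$. Treating a perturbation and its complex conjugate as independent unknowns $a,b$, with time dependence $e^{-izt}$, gives
$$
(H-\omega-z)a=w\beta\phi,\qquad (H-\omega+z)b=w\beta\phi,\qquad
w=\kappa S^{\kappa-1}\phi^T\beta(a+b). \tag{1}
$$
This is the eigenvalue problem for an operator $\mathcal H_\omega$ with domain $H^1(\mathbb R,\mathbb C^4)$. Its spectrum is invariant under $z\mapsto-z$ and $z\mapsto\bar z$. It is a relatively compact perturbation of a self-adjoint operator, so its nonreal spectrum consists of isolated eigenvalues of finite algebraic multiplicity. The wave is *spectrally stable* if $\sigma(\mathcal H_\omega)\subset\mathbb R$. The spectral parameter of [1] is $\lambda=-iz$.

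### Previous results

- Boussaïd and Comech [1] proved spectral stability in dimension $n$ for $\kappa\le 2/n$ and $\omega$ sufficiently close to $1$, under a gap and non-resonance condition on the limiting Schrödinger operator. In one dimension this covers $1<\kappa\le2$. They explicitly leave open the cubic case, which has a threshold resonance, and the case $\kappa<1$, which has additional eigenvalues.
- For $\kappa>2$, small-amplitude waves are unstable (Comech, Guan and Gustafson [2]; see [1] for noninteger powers).
- Aldunate, Ricaud, Stockmeyer and Van Den Bosch [3] excluded unstable eigenvalues *on the axis* $z\in i\mathbb R$ for a range of frequencies, namely $0.297<\omega<1$ when $\kappa=1$. They identify the exclusion of eigenvalues off the axes as the missing step.
- Aldunate, Ricaud and Stockmeyer [4] proved that $\pm\omega$ are the only gap eigenvalues of the self-adjoint operator $H$ if and only if $\kappa\ge1$.

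Stability of the cubic waves at all frequencies has been conjectured on numerical grounds [5, 6], with some controversy about small $\omega$; see [3, 6]. To my knowledge it had not been proved at any frequency.

### New results

**Theorem 1.** *Let $\kappa=1$. For every $\omega\in(0,1)$ the solitary wave is spectrally stable.*

**Theorem 2.** *There is a set $\mathcal E\subset(0,\frac12)$, with no accumulation point except possibly $0$, such that the following holds. Let $\kappa\in(0,1)\setminus\mathcal E$ and let $j$ be an integer with $1\le j<1/\kappa$. For all $\omega$ sufficiently close to $1$, the operator $\mathcal H_\omega$ has an eigenvalue*
$$
z=2\omega+\tfrac12 j\kappa(2-j\kappa)\epsilon^2+o(\epsilon^2),\qquad \operatorname{Im}z>0 .
$$
*In particular, small-amplitude waves are spectrally unstable for every $\kappa\in[\frac12,1)$.*

Theorem 1 supplies the endpoint missing from [1] and removes the small-amplitude restriction there. Theorem 2 shows that the resulting interval $1\le\kappa\le2$ cannot be extended downwards, so the gap condition in [1] cannot simply be dropped. Both theorems concern pure powers in one dimension. No claim is made for $\kappa\in\mathcal E$.

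For Theorem 1 we first remove the modes due to symmetries. This step is analogous to the Darboux transformations for NLS in [7, 8]. We then test the reduced equation with Fourier multipliers that are holomorphic in a strip. Their phases are constructed for real values of $z^2$ and transferred to complex values by a Poisson integral.

Theorem 2 rests on the known instability mechanism for embedded eigenvalues of negative Krein signature [9]. The difficulty is to prove that the coupling to the continuum does not vanish. We reduce this to the divergence of a series in an inner problem, an idea familiar from asymptotics beyond all orders [10].

## 2. A moving frame

Write $C=\cosh\theta$ and $\Sigma=\sinh\theta$. The explicit formulas give
$$
S'=-2\omega\Sigma S,\qquad \theta'=2\kappa(1-\omega C),\qquad S^\kappa=(\kappa+1)(1-\omega C). \tag{2}
$$
Let $\chi$ be $\phi$ with its components exchanged. Then
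$$
H\phi=\omega\phi,\quad H\chi=-\omega\chi,\quad J\phi=\beta\chi,\quad J\chi=\beta\phi,
$$
$$
\phi^T\beta\chi=0,\quad \chi^T\beta\chi=-S,\quad \phi^T\phi=\chi^T\chi=SC,\quad \phi^T\chi=S\Sigma .
$$
Write $a=a_1\phi+a_2\chi$ and $b=b_1\phi+b_2\chi$. Multiplying (1) by $\chi^T$ and $\phi^T$ gives
$$
\begin{aligned}
a_1'&=-z\Sigma a_1-(2\omega+z)Ca_2,& a_2'&=zCa_1+(2\omega+z)\Sigma a_2+w,\\
b_1'&=z\Sigma b_1-(2\omega-z)Cb_2,& b_2'&=-zCb_1+(2\omega-z)\Sigma b_2+w,
\end{aligned}\tag{3}
$$
where $w=\kappa S^\kappa(a_1+b_1)$.

## 3. Two identities for the cubic model

In Sections 3–5 we take $\kappa=1$, so that $\theta'=S$ and $S+2\omega C=2$. Suppose that $z\notin\mathbb R$ is an eigenvalue, and set
$$
\zeta=z^2,\qquad \Lambda=\zeta(\zeta-4\omega^2).
$$

### 3.1 Reduction to a scalar equation

Put $P=a_1+b_1$, $Q=a_1-b_1$, $R=a_2+b_2$ and $T=a_2-b_2$. By (3),
$$
\begin{aligned}
P'&=-z\Sigma Q-zCT-2\omega CR,& Q'&=-z\Sigma P-zCR-2\omega CT,\\
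R'&=zCQ+z\Sigma T+2\omega\Sigma R+2SP,& T'&=zCP+z\Sigma R+2\omega\Sigma T .
\end{aligned}
$$
Define
$$
\Phi=S\,(zCQ+z\Sigma T+2\omega\Sigma R+SP),\qquad
\begin{pmatrix}\Gamma\\ \tilde\Gamma\end{pmatrix}
=\begin{pmatrix}C&\Sigma\\ \Sigma&C\end{pmatrix}
\begin{pmatrix}\zeta(zQ-2\omega P)\\ z(\zeta-4\omega^2)T\end{pmatrix}.
$$
Differentiating, with $C'=S\Sigma$, $\Sigma'=SC$ and (2), gives successively
$$
\Phi'=-zS(zR+2\omega T),\qquad \Phi''+\zeta\Phi=-2\zeta SP, \tag{4}
$$
$$
(\Phi'/S)'+2\zeta\Phi/S=\Gamma, \tag{5}
$$
$$
S\Gamma'=2S\tilde\Gamma+(\zeta-4\omega^2)\Phi',\qquad (S\tilde\Gamma)'=S^2\Gamma+\Lambda SP .
$$
The last line and (4) imply
$$
-(S\Gamma')'+2S^2\Gamma=\Lambda\Phi. \tag{6}
$$
We have $\Phi\not\equiv0$. Otherwise (4) gives $P=0$, hence $w=0$, and the self-adjoint operator $H$ would have a nonreal eigenvalue.

Since $z\notin\mathbb R$, the limit of (1) at infinity has no purely imaginary exponents. Thus $a,b$ and all their derivatives are $O(e^{-\eta|x|})$ for some $0<\eta<\epsilon$. Consequently, with all derivatives,
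$$
\Phi=O(e^{-(\epsilon+\eta)|x|}),\qquad \Gamma=O(e^{(\epsilon-\eta)|x|}).
$$

The homogeneous version of (6) has the solutions $f_\pm=\omega+e^{\pm2\epsilon x}$, with $S(f_+'f_--f_+f_-')=8\epsilon^3$. No nonzero combination of them is $O(e^{\epsilon|x|})$. Hence $\Gamma$ is given by the Green function $f_+(\min(x,y))f_-(\max(x,y))/(8\epsilon^3)$, that is,
$$
2\epsilon^2\Gamma(x)=\frac{\Lambda}{4\epsilon}\int\Big[\omega^2+e^{-2\epsilon|x-y|}
+\omega e^{-\epsilon|x-y|}\sum_\pm e^{\pm\epsilon(x+y)}\Big]\Phi(y)\,dy. \tag{7}
$$

### 3.2 Fourier form

Let $N(k)=\int e^{-ikx}\Phi\,dx$ and $N_\pm(k)=N(k\pm i\epsilon)$. The function $N$ is holomorphic near the strip $|\operatorname{Im}k|\le\epsilon$ and decays rapidly in it. Put
$$
d(k)=k^2+\epsilon^2-2\zeta+\frac{\Lambda}{k^2+\epsilon^2}=\frac{D(k)}{k^2+\epsilon^2},\qquad
e(k)=k^2-2\zeta+\frac{\Lambda}{k^2+4\epsilon^2}=\frac{E(k)}{k^2+4\epsilon^2},
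$$
where
$$
D=(k^2+\epsilon^2-\zeta)^2-4\omega^2\zeta,\qquad E=(k^2-\zeta)(k^2-\zeta+4\epsilon^2)-4\zeta .
$$
Let $\mathcal A$ be the set of bounded continuous functions on the closed strip that are holomorphic inside it. All integrals in $k$ are over $\mathbb R$.

**Lemma 3.** *For all $\rho,g\in\mathcal A$, with $F(k)=g(k)N(k)\overline{N(\bar k)}$,*
$$
\frac\omega2\sum_\pm\int\rho(k\mp i\epsilon)\,d(k)|N_\pm|^2+\int\rho(k)e(k)|N|^2+\frac{\pi\omega^2\Lambda}{2\epsilon}\rho(0)|N(0)|^2=0, \tag{8}
$$
$$
\frac12\sum_\pm\int d(k)F(k\pm i\epsilon)=\int e(k)F(k)+\frac{\pi\Lambda}{2\epsilon}F(0). \tag{9}
$$

*Proof.* Let $\Upsilon$ have Fourier transform $\overline{\rho(\bar k)}N(k)$. Then $e^{\pm\epsilon x}\Upsilon\in H^1$. Multiply (5) by $2\epsilon^2\overline\Upsilon$ and integrate by parts. Insert (7) and
$$
2\epsilon^2/S=1+\tfrac\omega2(e^{2\epsilon x}+e^{-2\epsilon x}).
$$
Since $e^{-\mu|x|}/(2\mu)$ has Fourier transform $(k^2+\mu^2)^{-1}$, Parseval's formula gives (8).

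For the polynomial parts of $d$ and $e$, identity (9) is Cauchy's theorem. For the terms containing $\Lambda$, it is Parseval's formula combined with $2\cosh(\epsilon x)e^{-\epsilon|x|}=e^{-2\epsilon|x|}+1$. ∎

**Lemma 4.** *We have $\operatorname{Im}\zeta\ne0$ and $\operatorname{Re}\zeta>1+\omega^2$.*

*Proof.* Take $\rho=g=1$ and eliminate $N(0)$:
$$
\frac\omega2\int d(k)\big(|N_+|^2+|N_-|^2+2\omega\operatorname{Re}(N_+\overline{N_-})\big)+\epsilon^2\int e(k)|N|^2=0 .
$$
Both weights are positive almost everywhere. If $\zeta$ is real, then $\zeta<0$ and $d,e>0$, which is impossible. Next,
$$
\operatorname{Im}D=2\operatorname{Im}\zeta\,(\operatorname{Re}\zeta-k^2-1-\omega^2),\qquad
\operatorname{Im}E=2\operatorname{Im}\zeta\,(\operatorname{Re}\zeta-k^2-2-2\epsilon^2).
$$
Taking imaginary parts therefore excludes $\operatorname{Re}\zeta\le1+\omega^2$. ∎

## 4. Phase functions for a real spectral parameter

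This section contains only statements about explicit functions.

For real $k$, both $D$ and $E$ are monic quadratic polynomials in $\zeta$. Their roots are, respectively,
$$
(\sqrt{1+k^2}\mp\omega)^2\qquad\text{and}\qquad k^2+2+2\epsilon^2\mp2\sqrt{k^2+(1+\epsilon^2)^2}.
$$
These roots are nonnegative and increase with $|k|$.

For $\xi\in\mathbb R$ let $n_\xi(k)$, $m_\xi(k)$ and $l_\xi$ be the numbers of roots of $D$, $E$ and $\Lambda$ that are smaller than $\xi$. All three vanish for $\xi\le0$. For $\xi=r^2$ with $r>0$,
$$
n_\xi=1_{|k|<k_+}+1_{|k|<k_-},\qquad m_\xi=1_{|k|<k_1}+1_{|k|<k_2},
$$
where $k_\pm,k_1,k_2\ge0$ are given by
$$
k_\pm^2=(\xi-\epsilon^2\pm2\omega r)_+,\qquad k_{1,2}^2=\big(\xi-2\epsilon^2\pm2\sqrt{\xi+\epsilon^4}\big)_+ .
$$
In particular, $k_->0$ exactly when $r>1+\omega$, and $k_2>0$ exactly when $\xi>4+4\epsilon^2$.

Set
$$
X(k)=\cosh\frac{\pi k}{2\epsilon},\qquad K(k)=\frac1{2\epsilon X(k)},\qquad \sigma_\pm=\sinh\frac{\pi k_\pm}{2\epsilon}.
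$$
Then $\int K=1$. The harmonic measure of the strip at $0$ has density $K/2$ on each boundary line. Integration and the addition formula for the tangent give
$$
h(s):=\int_{\epsilon s}^\infty K=\frac2\pi\arctan e^{-\pi s/2}=\frac1\pi\operatorname{arccot}\sinh\frac{\pi s}2,
$$
$$
U(k):=(K*n_\xi)(k)=\frac2\pi\sum_\pm\arctan\frac{\sigma_\pm}{X(k)} . \tag{10}
$$
Thus $U$ is even and nonincreasing in $|k|$, and $0\le U<2$. Write
$$
U_1=U(k_1),\qquad U_2=U(k_2),\qquad \delta=U_2-U_1,\qquad X_1=X(k_1).
$$

**Lemma 5.** *(i) If $\xi\ge1$, then $k_1>k_+$ and $0<U_1<\frac12$. (ii) If $k_2>0$, then $U_2>\frac32$, and hence $\delta>1$.*

*Proof.* (i) We have $k_+>0$ and
$$
k_1^2-k_+^2\ge(1-\omega)(2r-1-\omega)>0.
$$
If $k_-=0$, the claim follows from (10), because $\sigma_+<X_1$.

Suppose $k_->0$, and evaluate $D,E,e,\Lambda$ at $\zeta=\xi>4\omega^2$. Since $e(k_1)=0$ and $\Lambda>0$, we have $k_1^2<2\xi$. Hence
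$$
\prod_\pm(k_1^2-k_\pm^2)=D(k_1)-E(k_1)=\epsilon^2(6\xi-2k_1^2+\epsilon^2)\ge2\epsilon^2\xi .
$$
Also $\prod_\pm(k_1+k_\pm)\le2k_1^2+k_+^2+k_-^2\le6\xi$. So the numbers $s_\pm=(k_1-k_\pm)/\epsilon$ satisfy $s_+s_-\ge\frac13$. Using $\sinh x\sinh y\ge xy(1+xy/6)^2$ for $x,y>0$,
$$
\sinh\frac{\pi s_+}2\,\sinh\frac{\pi s_-}2\ge\frac{\pi^2}{12}\Big(1+\frac{\pi^2}{72}\Big)^2>1 .
$$
Therefore $U_1\le h(s_+)+h(s_-)<\frac12$.

(ii) Here $r>2$, $k_2<r-1$ and $k_\pm<r+1$. Moreover $k_\pm^2-k_2^2\ge\epsilon^2+2r(1\pm\omega)$. It follows that
$$
k_\pm-k_2\ge1\pm\omega,\qquad k_-^2-k_2^2\ge3\epsilon^2 .
$$
Let $s=\min\{1,(k_--k_2)/\epsilon\}$, so that $s\ge\nu$. Then
$$
(k_+-k_2)/\epsilon\ge1/\nu\ge1/s,\qquad (k_\pm+k_2)/\epsilon\ge\sqrt3/s .
$$
For $y\ge1$ we have $h(y)\le\frac2\pi e^{-\pi y/2}\le\frac1{7y}$. Convexity of $h$ on $[0,1]$ then gives $h(s)\le\frac12-\frac{5s}{14}$. Thus
$$
2-U_2=\sum_\pm\Big[h\Big(\frac{k_\pm-k_2}\epsilon\Big)+h\Big(\frac{k_\pm+k_2}\epsilon\Big)\Big]
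\le\frac12-\frac{5s}{14}+\frac s7\Big(1+\frac2{\sqrt3}\Big)<\frac12 .\qquad∎
$$

For $\xi\le0$ put $u_\xi=-\frac12$ and $c_\xi=1$. For $\xi>0$ put
$$
u_\xi(k)=\frac{n_\xi(k)-U_1}{\max(1,\delta)},\qquad
c_\xi=\min_{j=0,1,2}\Big|\sin\frac{\pi(j-U_1)}{\max(1,\delta)}\Big| .
$$
In both cases let
$$
v_\xi=K*u_\xi,\qquad \tau_\xi=l_\xi-1-v_\xi(0).
$$
For $\xi>0$ the quantities $c_\xi$ and $\delta$ are continuous in $(\omega,\xi)$. So is $\tau_\xi$, away from $\xi=4\omega^2$.

**Lemma 6.** *We have*
$$
0\le n_\xi-u_\xi\le1,\qquad 0\le m_\xi-v_\xi\le1, \tag{11}
$$
*and $c_\xi>0$ for $\xi\ge1$. Moreover $|\tau_\xi|\le1$, and $\tau_\xi=-\frac12$ for $\xi\le0$. Finally, $\tau_\xi>0$ if and only if $\xi>4\omega^2$ and $\delta<1$. In that case $\tau_\xi=1-\delta$ and $\xi<8$.*

*Proof.* The case $\xi\le0$ is immediate, so let $\xi>0$.

Suppose $\delta\le1$. Then $k_2=0$ by Lemma 5(ii). Also $U_1<1$, by (10) if $k_-=0$ and by Lemma 5(i) otherwise. Now $n_\xi-u_\xi=U_1$. The function $v_\xi=U-U_1$ lies in $[0,1]$ for $|k|<k_1$ and in $[-1,0]$ elsewhere. This gives (11). Here $c_\xi=\sin\pi U_1$, which is positive for $\xi\ge1$.

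Suppose $\delta>1$. Then $0<U_1<1<U_2<2$, so $(j-U_1)/\delta\in(j-1,j)$ for $j=0,1,2$. The function $v_\xi$ takes values in $(-1,2)$, decreases in $|k|$, equals $1$ at $k_2$, and equals $0$ at $k_1$. This gives (11) and $c_\xi>0$.

Finally, $v_\xi(0)=\delta$ if $\delta<1$, and $v_\xi(0)\in[1,2]$ if $\delta\ge1$. By (11), $v_\xi(0)\in[0,1]$ if $0<\xi\le4\omega^2$. The claims about $\tau_\xi$ follow. ∎

When $\tau_\xi>0$, the last term of (8) will have an unfavourable sign. The next lemma allows us to control it with (9). For $\xi\ge1$ with $\delta<1$, define
$$
\gamma_\xi=\min\Big\{\sin\pi\delta,\ \omega c_\xi\frac{X_1-1}{X_1+1}\Big\}.
$$
For all other $\xi$ put $\gamma_\xi=0$.

**Lemma 7.** *(i) For every $\xi$ there is $g\in\mathcal A$ with $g(0)=\gamma_\xi$, $|g|\le\omega c_\xi$ in the strip, and $|g|\le|\sin\pi v_\xi|$ on $\mathbb R$.*

*(ii) If $\xi\ge1+\omega^2$ and $\delta<1$, then $\gamma_\xi>\omega^2\sin\pi\delta$.*

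*Proof.* (i) We may assume $\xi\ge1$ and $\delta<1$, since otherwise $g=0$ works. Then $k_2=0$, $\delta>0$, $v_\xi=U-U_1$, and $c:=c_\xi=\sin\pi U_1$. Put
$$
G=\frac{X_1-X}{X_1+X},\qquad q=\frac{\sin\pi(U-U_1)}{G}.
$$
Since $\operatorname{Re}X\ge0$ in the strip, $G\in\mathcal A$ and $|G|\le1$.

Let $p=\sigma_+\sigma_-$, $\sigma=\sigma_++\sigma_-$, $Z=X-p/X$ and $Z_1=Z(k_1)$. By (10), $\cot(\pi U/2)=Z/\sigma$, so $Z_1>0$. The addition formulas give
$$
\sin\pi(U-U_1)=\frac{2\sigma(Z_1-Z)(ZZ_1+\sigma^2)}{(Z^2+\sigma^2)(Z_1^2+\sigma^2)},\qquad c=\frac{2\sigma Z_1}{Z_1^2+\sigma^2}.
$$
Hence
$$
\frac qc=(X+X_1)\Big(1+\frac p{XX_1}\Big)\frac{Z+\sigma^2/Z_1}{Z^2+\sigma^2}. \tag{12}
$$
The product of the first two factors is at least $Z+Z_1$. So $q\ge c$ wherever $Z\ge0$.

Where $Z<0$ we have $U>1$. Then $\frac12<U-U_1\le\delta<1$ and $0<G\le G(0)$, so $q\ge q(0)$. Therefore $g=\min\{q(0),\omega c\}\,G$ has the required properties.

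(ii) It suffices to prove
$$
q(0)/c-1<(1-\omega)/\omega. \tag{13}
$$
Let $y_\pm=k_\pm^2/\epsilon^2$ and $y=y_++y_-$. Write
$$
M(y)=\cosh\big(\tfrac\pi2\sqrt y\big)=(1+y)\Pi(y),\qquad \Pi(y)=\prod_{n=3,5,7,\dots}(1+y/n^2).
$$
The sum of $n^{-2}$ over these $n$ is $\pi^2/8-1\in(0.2,\,0.234)$. Hence
$$
\Pi(y)\ge1+y/5,\qquad \Pi(y+2)\le1.6\,\Pi(y),\qquad M(y)\le M(y_+)M(y_-).
$$
Since $y(3+y)\le\frac98(1+y)^2$, we obtain
$$
\frac{yM(y+2)}{M(y)^2}\le\frac{1.8}{\Pi(y)}. \tag{14}
$$

From $2\sqrt{r^2+\epsilon^4}\le2r+\epsilon^2$ we get
$$
\frac{k_1^2-k_+^2}{\epsilon^2}\le\frac{2r}{1+\omega}\le2+y_- .
$$
For the last step when $r>1+\omega$, use $y_-\ge k_-^2\ge2(r-1-\omega)$. Thus $X_1\le M(y+2)$. At $k=0$ we also have $X=1$, $Z=1-p$ and $Z^2+\sigma^2=M(y_+)^2M(y_-)^2$.

*Case $k_-=0$.* The hypothesis $\xi\ge1+\omega^2$ gives $y\ge2\omega/(1-\omega)$. Since $\sigma<X_1\le M(y+2)$, formulas (12) and (14) give
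$$
\frac{q(0)}c-1=\frac{X_1+\sigma^2/X_1}{M(y)^2}
\le\frac{M(y+2)}{M(y)^2}+\frac1{M(y+2)}
\le\frac{1.8+y/3}{y\,\Pi(y)}<\frac2y .
$$
This proves (13).

*Case $k_->0$.* Now $y_+\ge4\omega/(1-\omega)$. We claim that
$$
\frac{q(0)}c\le\frac{1+X_1}{M(y)^2}+\frac{X_1+1}{X_1-1}.
$$
If $p<1$, this follows from (12), because
$$
(1+p/X_1)(1-p)\le1,\qquad \frac{1+p/X_1}{Z_1}=\frac{X_1+p}{X_1^2-p}\le\frac1{X_1-1}.
$$
If $p\ge1$, then $U(0)\ge1$ and $1-U_1\le\delta<1$. So $\sin\pi\delta\le c$ and $q(0)/c\le1/G(0)$, which again gives the claim.

Using (14), $y/M(y)^2\le\frac14$ and $X_1-1\ge\pi^2y_+/8$, we conclude that
$$
\frac{q(0)}c-1\le\frac{\frac14+1.8+16/\pi^2}{y_+}<\frac4{y_+}.
$$
This proves (13). ∎

## 5. Proof of Theorem 1

Let $z$ be a nonreal eigenvalue. By Lemma 4 and symmetry, we may assume $\operatorname{Im}\zeta>0$ and $\operatorname{Re}\zeta>1+\omega^2$. For a bounded function of $\xi$, denote its Poisson average by
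$$
\langle f\rangle=\frac1\pi\int_{\mathbb R}\frac{\operatorname{Im}\zeta}{|\xi-\zeta|^2}\,f_\xi\,d\xi .
$$

**Proposition 8.** *There is a constant $A_\omega$, locally bounded in $\omega\in(0,1)$ and independent of $\zeta$, such that*
$$
\langle\tau\rangle>0,\qquad \langle c\rangle\le A_\omega|\Lambda|\langle\tau\rangle,\qquad \langle\gamma\rangle\le\omega^2\sin\pi\langle\tau\rangle . \tag{15}
$$

*Proof.* For real $\xi_0$ we have $\arg(\xi_0-\zeta)=-\pi\langle1_{\xi>\xi_0}\rangle$. Factoring $D$, $E$ and $\Lambda$ therefore gives
$$
\arg d(k)=-\pi\langle n(k)\rangle,\qquad \arg e(k)=-\pi\langle m(k)\rangle,\qquad \arg\Lambda=-\pi\langle l\rangle .
$$

*The multiplier.* The bounded function $\langle u\rangle(k)$ is Lipschitz. Indeed, if $\zeta_\pm(k)$ are the roots of $D$, its derivative is bounded by
$$
\sum_\pm\frac{|\zeta_\pm'(k)|\operatorname{Im}\zeta}{\pi|\zeta_\pm(k)-\zeta|^2},
$$
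which is bounded in $k$.

The function $W=K*\langle u\rangle$ extends holomorphically to the open strip. The kernel $\operatorname{Re}K(k+iy)$ is a positive approximate identity as $|y|\uparrow\epsilon$. The kernel $\operatorname{Im}K(k+iy)$ is odd in $k$ and bounded in modulus by $(2\epsilon|\sinh(\pi k/2\epsilon)|)^{-1}$. Together with the Lipschitz bound, these facts show that $W\in\mathcal A$ and $\operatorname{Re}W(k\pm i\epsilon)=\langle u(k)\rangle$. Also $W(\bar k)=\overline{W(k)}$.

Thus $\rho=\exp(i\pi W)$ belongs to $\mathcal A$, and for real $k$,
$$
\rho(k)=\exp(i\pi\langle v(k)\rangle),\qquad \arg\rho(k\pm i\epsilon)=\pi\langle u(k)\rangle,\qquad |\rho(k+i\epsilon)\rho(k-i\epsilon)|=1 .
$$

*The first inequality.* Set
$$
I=\int|d(k)|\,|N_+N_-|>0,\qquad I_0=\frac{\pi|\Lambda|}{2\epsilon}|N(0)|^2 .
$$
By (11) and the concavity of the sine on $[0,\pi]$,
$$
\sin\pi\langle n-u\rangle\ge\langle c\rangle,\qquad \sin\pi\langle m-v\rangle\ge\langle|\sin\pi v|\rangle .
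$$
Take minus the imaginary part of (8), and apply the arithmetic–geometric mean inequality to the two boundary terms. This gives
$$
\omega\langle c\rangle I+\int\langle|\sin\pi v|\rangle\,|e(k)|\,|N|^2\le\omega^2I_0\sin\pi\langle\tau\rangle . \tag{16}
$$
The left side is positive. Since $|\tau_\xi|\le1$, it follows that $I_0>0$ and $\langle\tau\rangle>0$.

*The second inequality.* Subharmonicity of $\log|N|$ and Jensen's inequality give
$$
\log|N(0)|^2\le\int K\log|N_+N_-|\le\log I+\int K\log K-\int K\log|d(k)| .
$$
For every $k_0\in\mathbb C$ we have $\int K\log|k-k_0|\ge-2\sup K=-1/\epsilon$. As $D$ is monic of degree four in $k$, the integral $\int K\log|d|$ is bounded below independently of $\zeta$. So $I_0\le A'_\omega|\Lambda|I$, with $A'_\omega$ locally bounded. Insert this into (16).

*The third inequality.* Apply (9) with the function $g$ of Lemma 7(i). For each $\xi$,
$$
\gamma_\xi I_0\le\omega c_\xi I+\int|\sin\pi v_\xi|\,|e(k)|\,|N|^2 .
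$$
Average in $\xi$, use (16), and divide by $I_0$. ∎

Let $\Omega\subset(0,1)$ be the set of frequencies for which $\mathcal H_\omega$ has a nonreal eigenvalue. We show that $\Omega$ is open, closed, and not all of $(0,1)$.

**$\Omega$ is open.** The difference $\mathcal H_{\omega'}-\mathcal H_\omega$ is bounded and tends to zero in norm as $\omega'\to\omega$. Isolated eigenvalues of finite multiplicity persist under such perturbations, and limits of spectral points belong to the spectrum [11, Ch. IV, §3].

**$\Omega$ is closed in $(0,1)$.** By Lemma 6 and (15),
$$
0<\langle\tau\rangle\le\langle1_{(0,8)}\rangle-\tfrac12\langle1_{(-32,0)}\rangle .
$$
As $|\zeta|\to\infty$, the ratio of the maximum to the minimum of the Poisson density on $[-32,8]$ tends to $1$. The right side then becomes negative. So $|\zeta|$ is bounded by an absolute constant.

Let $\omega_j\in\Omega$ converge to $\omega\in(0,1)$. After passing to a subsequence, the corresponding $\zeta_j$ converge. If the limit is nonreal, then $\omega\in\Omega$.

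Suppose instead that the limit is a real number $\xi$. Then $\xi\ge1+\omega^2$, and the Poisson measures concentrate at $\xi$. Since $c_\xi>0$, the second inequality in (15) shows that $\Lambda$ does not tend to zero, so $\xi\ne4\omega^2$. The same inequality then gives $\tau_\xi>0$. By Lemma 6, $\delta<1$ and $\tau_\xi=1-\delta$. Both $\gamma$ and $\tau$ are continuous at $(\omega,\xi)$, so the third inequality gives $\gamma_\xi\le\omega^2\sin\pi\delta$. This contradicts Lemma 7(ii).

**Small frequencies are not in $\Omega$.** Implied constants in this step are absolute. For $\omega<\frac12$ and $1\le\xi\le8$ we have $\sqrt\omega\le k_+<k_1$ and $1\le k_1\le4$. By (10),
$$
U_1\gtrsim\sqrt\omega,\qquad U(0)-U_1\gtrsim\sqrt\omega,\qquad \frac{X_1-1}{X_1+1}\gtrsim1 .
$$
Using $U_1<\frac12$ and $\sin\pi\delta\ge2\delta(1-\delta)$ for $0\le\delta\le1$, we obtain
$$
\gamma_\xi\gtrsim\omega^{3/2}(\tau_\xi)_+\qquad\text{for all }\xi\ge1 .
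$$

As $(\omega,\xi)\to(0,1)$ we have $k_\pm\to0$, and hence $\delta\to0$. So there is a fixed $a_0\in(0,1)$ such that $\tau_\xi\ge\frac12$ on $[1,1+a_0]$ for all small $\omega$. Since $\operatorname{Re}\zeta>1$,
$$
|\zeta-(1+a_0s)|\le|\zeta-(1-s)|\qquad(0\le s\le1).
$$
Thus $\langle1_{(0,1)}\rangle\le a_0^{-1}\langle1_{(1,1+a_0)}\rangle$. With (15) this yields
$$
0<\langle\tau\rangle\le(1+2/a_0)\langle\tau_+1_{\xi>1}\rangle
\lesssim\omega^{-3/2}\langle\gamma\rangle\le\pi\omega^{1/2}\langle\tau\rangle ,
$$
which is impossible for small $\omega$.

Since $(0,1)$ is connected, $\Omega$ is empty. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

This section uses only the notation of Sections 1 and 2. Fix $0<\kappa<1$ and an integer $1\le j<1/\kappa$. Put $s_j=1-j\kappa\in(0,1)$. We use the classical Pöschl–Teller spectrum: the eigenvalues of $-\partial_y^2-(\kappa+1)\operatorname{sech}^2\kappa y$ are $-(1-n\kappa)^2$, for integers $0\le n<1/\kappa$. Superscripts $(1),(2)$ denote spinor components.

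### Step 1. An outgoing solution

For complex $s$ near $s_j$ and small $\epsilon$, set
$$
z=\omega+\sqrt{1-\epsilon^2s^2},\qquad E_\pm=\omega\pm z,\qquad \mu_-=\epsilon s,\qquad \mu_+=-i\sqrt{E_+^2-1}=-i\sqrt8+O(\epsilon^2).
$$
The operator $J\partial_x+\beta-E_\pm$ has the fundamental solution
$$
\mathcal R_\pm(x)=\Big(\frac{\beta+E_\pm}{2\mu_\pm}-\frac{\operatorname{sgn}x}2J\Big)e^{-\mu_\pm|x|}.
$$
Consider the integral equations
$$
a=\mathcal R_+*(S^\kappa\beta a+w\beta\phi),\qquad b=\mathcal R_-*(S^\kappa\beta b+w\beta\phi). \tag{17}
$$
Their solutions satisfy (1). In the variable $y=\epsilon x$, write (17) as $(a,b)=\mathcal K_\epsilon(s)(a,b)$ in $L^2(e^{-2\kappa|y|}dy)$.

The potential divided by $\epsilon^2$ is $O(e^{-2\kappa|y|})$. As $\epsilon\to0$,
$$
\epsilon^{-2}S^\kappa\to\tfrac{\kappa+1}2\operatorname{sech}^2\kappa y,\qquad \phi/\sqrt S\to(1,0)^T,\qquad
\epsilon\mathcal R_+\to0,\qquad \epsilon\mathcal R_-\to\frac{\beta-1}{2s}e^{-s|y|}.
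$$
By dominated convergence, the holomorphic family $\mathcal K_\epsilon(s)$ converges in Hilbert–Schmidt norm, locally uniformly in $s$. The only nonzero entry of the limit $\mathcal K_0(s)$ is
$$
b^{(2)}\mapsto(-\partial_y^2+s^2)^{-1}(\kappa+1)\operatorname{sech}^2(\kappa y)\,b^{(2)} .
$$
So the regularized determinant $\det_2(1-\mathcal K_0(s))$ has an isolated zero at $s_j$. By Hurwitz's theorem, (17) has a nonzero solution for some $s=s(\epsilon)\to s_j$. The corresponding $z$ has the expansion stated in Theorem 2.

### Step 2. The sign of $\operatorname{Im}z$

Normalize the solution in the weighted space. By (17), there is $\eta>0$ independent of $\epsilon$ such that
$$
b=O(e^{-\eta|y|}),\qquad a=a_{\rm out}+O(\epsilon e^{-\eta|y|}).
$$
Here $a_{\rm out}=A_\pm e^{-\mu_+|x|}$ solves the free equation on $\pm x>0$, and $A_\pm=O(\epsilon)$. The normalization therefore gives
$$
L:=\int\big(|b|^2-|a|^2+|a_{\rm out}|^2\big)\,dx\ge\epsilon^{-1}(1-O(\epsilon^2))>0 .
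$$

By (1), the current $\mathcal J=-\operatorname{Im}\big(\overline{a^{(1)}}a^{(2)}+\overline{b^{(1)}}b^{(2)}\big)$ satisfies
$$
\mathcal J'=\operatorname{Im}z\,(|b|^2-|a|^2).
$$
The same identity holds for $(a_{\rm out},0)$ on each half-line, and $A_\pm^{(2)}=\pm\mu_+A_\pm^{(1)}/(1+E_+)$. Subtract the two identities and integrate:
$$
L\operatorname{Im}z=\mathcal J_{\rm out}(0+)-\mathcal J_{\rm out}(0-)
=\big(2^{-1/2}+o(1)\big)\big(|A_+^{(1)}|^2+|A_-^{(1)}|^2\big).
$$
Thus $\operatorname{Im}z\ge0$.

If $\operatorname{Im}z>0$, then $\operatorname{Re}\mu_+>0$ and we have the required eigenfunction. Otherwise $z$ and $s$ are real, $A_\pm=0$, and $(a,b)$ is an exponentially decaying eigenfunction of an embedded eigenvalue. We now suppose that this happens along a sequence $\epsilon\to0$, and show that $\kappa$ lies in a discrete set.

### Step 3. The inner problem

Use $t=\tanh(\theta/2)\in(-\nu,\nu)$ as the independent variable. Then
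$$
\partial_x=\kappa(1+\omega)(\nu^2-t^2)\partial_t,\qquad C=\frac{1+t^2}{1-t^2},\qquad \Sigma=\frac{2t}{1-t^2}.
$$
By (2), the only singularities of (3) in the disc $|t|<1$ are simple poles at $\pm\nu$.

At $x=+\infty$ the coefficient matrix of (3) has the eigenvalues $\epsilon\pm\mu_+$ and $\epsilon\pm\mu_-$, where now $\mu_+$ is purely imaginary and $\mu_->0$. Decay of $(a,b)$ selects $\epsilon-\mu_-$. At $t=\nu$ this corresponds to the Frobenius exponent
$$
\alpha=\frac{s-1}{2\kappa},
$$
which has strictly the largest real part of the four. So the solution is $(\nu-t)^\alpha$ times a function holomorphic at $\nu$. The analogous statement holds at $-\nu$.

Put $b_3=(z-2\omega)b_2$, noting that $z\ne2\omega$. It follows that
$$
Y=(\nu^2-t^2)^{-\alpha}(a_1,a_2,b_1,b_3)
$$
extends to a nonzero holomorphic function on $|t|<1$.

Normalize so that $\max_{|t|=1/2}|Y|=1$. As $\epsilon\to0$ we have $\nu\to0$, $z\to2$ and $\alpha\to-j/2$. The coefficients of the linear system for $Y$ converge uniformly on compact subsets of $0<|t|<1$. Gronwall's inequality along radii and the maximum principle bound $Y$ uniformly on $|t|\le\frac34$. By Montel's theorem, a subsequence has a nonzero holomorphic limit $Y_0$.

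Hence $t^{-j}Y_0$ is a nonzero solution, meromorphic at $0$ with a pole of order at most $j$, of
$$
\begin{aligned}
a_1'&=-2\Sigma a_1-4Ca_2,& b_1'&=2\Sigma b_1+Cb_3,\\
a_2'&=2Ca_1+4\Sigma a_2+g(1-C)(a_1+b_1),\qquad& b_3'&=0 .
\end{aligned}\tag{18}
$$
Here $'=-2\kappa t^2\partial_t$ and $g=\kappa(\kappa+1)$.

The constant $b_3$ is nonzero. Indeed, if $b_3=0$, a nonzero $b_1$ would behave like $t^{-2/\kappa}$. This is impossible because $j<1/\kappa$, so $b_1=0$. The equations for $a_1,a_2$ would then force their lowest Laurent coefficients to vanish, and the whole solution would be zero.

System (18) is invariant under $(a_1,a_2,b_1,b_3)(t)\mapsto(-a_1,a_2,-b_1,b_3)(-t)$. After averaging, we may assume that $a_1,b_1$ are odd and $a_2$ is even. With $\varsigma=-t^2/(1-t^2)$, we then have convergent Laurent series with finite principal parts:
$$
a_1=-\Sigma\sum p_n\varsigma^n,\qquad a_2=\sum q_n\varsigma^n,\qquad b_1=\frac\Sigma g\sum B_n\varsigma^n .
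$$
Insert them in (18), using
$$
C=1-2\varsigma,\qquad \Sigma^2=-4\varsigma(1-\varsigma),\qquad \varsigma'=-2\kappa\varsigma\Sigma,\qquad \Sigma'=4\kappa\varsigma C .
$$
The equation for $b_1$ becomes
$$
(2+\kappa(2n+1))B_n-(2+2\kappa n)B_{n-1}=\tfrac14gb_3(\delta_{n,-1}-2\delta_{n,0}).
$$
We have $B_n=0$ when $2n+1<-j$, and the coefficient of $B_n$ is positive otherwise. So $B_n=0$ for $n\le-2$. After rescaling the solution,
$$
B_{-1}=-1,\qquad B_0=\frac{2(1-\kappa)}{2+\kappa},\qquad B_n=\frac{2+2\kappa n}{2+\kappa+2\kappa n}B_{n-1}\quad(n\ge1). \tag{19}
$$
The equations for $a_1$ and $a_2$ become
$$
\begin{aligned}
q_{n+1}&=2q_n+\kappa p_n+2(\kappa n-1)(p_n-p_{n-1}),\\
p_n&=(2-g)p_{n-1}+(2+\kappa n)q_n+B_{n-1}.
\end{aligned}\tag{20}
$$
They force $p_n=q_n=0$ for $n<0$ and determine all other coefficients.

### Step 4. Divergence of the series

Define $p_n$ by (19) and (20) for all complex $\kappa$ with $\operatorname{Re}\kappa>0$. Then $|B_n|\le|B_0|$ for $n\ge0$. Eliminating $q_n$ gives, locally uniformly in $\kappa$,
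$$
p_{n+1}=(\lambda_n+O(1))p_n+O(n^2)p_{n-1}+O(1),\qquad \lambda_n=\kappa n(2\kappa n+3\kappa+2). \tag{21}
$$
Thus $x_n=p_n/(\lambda_1\cdots\lambda_{n-1})$ satisfies
$$
|x_{n+1}-x_n|\le O(n^{-2})\,(1+|x_n|+|x_{n-1}|).
$$
So $x_n$ converges locally uniformly to a function $\mathcal S(\kappa)$ that is holomorphic for $\operatorname{Re}\kappa>0$. If $\mathcal S(\kappa)\ne0$, then $p_n$ grows factorially. This contradicts the convergence established in Step 3.

It remains to show that $\mathcal S(\kappa)>0$ for $\frac12\le\kappa<1$. In this range $g<2$ and $B_n>0$ for $n\ge0$. The recurrences give $q_0=0$, $p_0=-1$, $q_1=2-\kappa$, and
$$
p_1=2+\kappa+B_0\in(2,3),\qquad q_2=2+(3\kappa-2)p_1>0,
$$
$$
p_2=4(1+\kappa)+(5\kappa^2+\kappa-2)p_1+B_1>5>p_1 .
$$
For $n\ge2$ we have $\kappa n\ge1$. Induction in (20) therefore gives
$$
q_{n+1}\ge\kappa p_n,\qquad p_{n+1}\ge\kappa(2+\kappa(n+1))p_n>p_n .
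$$
In particular $p_{n-1}/p_n\to0$. Then (21) gives $p_{n+1}/p_n\sim\lambda_n$. A second use of (21) gives $x_{n+1}/x_n=1+O(n^{-2})$. As $x_n>0$ for $n\ge1$, we conclude that $\mathcal S(\kappa)>0$.

Set $\mathcal E=\{\kappa\in(0,1):\mathcal S(\kappa)=0\}$. This set lies in $(0,\frac12)$. Since $\mathcal S$ is holomorphic and not identically zero, $\mathcal E$ can accumulate only at $0$. For $\kappa\notin\mathcal E$, the alternative $\operatorname{Im}z=0$ in Step 2 cannot occur along any sequence $\epsilon\to0$. Theorem 2 is proved. ∎
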